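# Irrationality of non-critical $L$-values of theta series

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all integers $n\ge k\ge2$, we prove that the value at $n$ of the $L$-series of an explicit cusp form of weight $k$, attached to the quadratic form $x^2+dy^2$, is irrational for all but finitely many $d$. The proof rests on an independence theorem for values of $G$-functions whose constants do not depend on the degree of the argument.

## 1. Introduction

The $L$-series of a cusp form $g=\sum_{r\ge1}a_rq^r$ of weight $k\geq 2$, where $q=e^{2\pi i\tau}$, is
$$L(g,s)=\sum_{r\ge1}a_rr^{-s}.$$
Its critical integers are $1,\dots,k-1$. The values at the integers $n\ge k$ are related to regulators [Bei], [De], and they are periods up to a power of $\pi$ [KZ]. They also occur in formulas for Mahler measures [RV], [Ber].

These values are expected to be transcendental, but even their irrationality is a long-standing problem. We know of no published proof of it for any cusp form of weight $k\ge2$. Beukers [Beu] used Eichler integrals to obtain irrationality statements in the critical range. Koutschan and Zudilin [KoZ] constructed rational approximations to certain quotients $L(E,2)/(\pi L(E,1))$, but these do not give irrationality. The theorem of Calegari, Dimitrov and Tang [CDT] and the results announced in [Op] concern Dirichlet $L$-functions.

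We solve the problem here for all but finitely many members of an explicit family, in each weight and at each integer $n\ge k$. For $k\ge2$ and $d\ge1$, put
$$g_{k,d}(\tau)=\frac12\sum_{x,y\in\mathbb Z}\varphi_k(x)\,(x+y\sqrt{-d})^{k-1}q^{x^2+dy^2},\qquad \varphi_k(x)=\cos\frac{\pi(x-k+1)}2 .$$
This is a cusp form of weight $k$ on $\Gamma_1(64d)$ with integer coefficients [Mi, §4.9]. For instance, $g_{2,d}=\eta(8\tau)^3\sum_yq^{dy^2}$.

The numbers $L(g_{k,d},n)$ can be written in terms of $G$-functions evaluated at reciprocals of singular moduli. The theorems of Bombieri [Bo] and of the Chudnovskys [CC] exclude relations between values of $G$-functions at algebraic points close to $0$, but the required closeness depends on the degree of the point. They do not suffice for singular moduli, whose degree tends to infinity while their height grows slowly. Among recent developments, Orr [Or] has made the Bombieri–André bounds explicit, and Baldi, Binyamini and Urbanik [BBU] have excluded relations of bounded degree at a dense, non-explicit set of points. Our first theorem takes advantage of a large degree.

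For an algebraic number $\alpha$ of degree $D$, let $h(\alpha)$ be its absolute logarithmic height and $m(\alpha)=Dh(\alpha)$ its logarithmic Mahler measure. All number fields are subfields of $\mathbb C$.

**Theorem 1.1.** *Let $F_1,\dots,F_s\in\mathbb Q[[z]]$ be $G$-functions, linearly independent over the algebraic closure of $\mathbb Q(z)$. There are constants $\rho\in(0,1)$ and $C,\kappa>0$, depending only on these functions, with the following property. Let $\alpha$ be algebraic of degree $D$, with $0<|\alpha|<\rho$. If $F_1(\alpha),\dots,F_s(\alpha)$ are linearly dependent over an extension of $\mathbb Q(\alpha)$ of degree $e$, then*
$$D\le C\left(\frac{e\,(D+m(\alpha))}{\log(1/|\alpha|)}\right)^{\kappa}.$$

We call numbers $x_1(d),\dots,x_r(d)$, depending on an integer $d\geq 1$, *asymptotically independent* if the following holds. For each $t\ge1$ there are $\varepsilon>0$ and $d_0$ such that, for every $d\ge d_0$, no non-zero polynomial of degree at most $t$, with coefficients in a number field of degree at most $d^\varepsilon$, vanishes at $(x_1(d),\dots,x_r(d))$.

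For a modular form $G=\sum_{r\ge0}c_rq^r$, put
$$S_\nu(G;\tau)=\sum_{r\ge1}\frac{c_r}{r^\nu}\,q^r .$$

**Theorem 1.2.** *Let $G_1,\dots,G_m$ be linearly independent holomorphic modular forms on $\Gamma_1(N)$, of integer weights $w_a\ge3$, with rational Fourier coefficients. Fix an integer $M\ge1$. Then the numbers*
$$\pi,\qquad S_\nu\big(G_a;\,i\sqrt d/M\big)\quad(1\le a\le m,\ 1\le\nu\le w_a-1)$$
*are asymptotically independent.*

**Theorem 1.3.**

*1) Let $n\ge k\ge2$ and $j$ be integers. Then $L(g_{k,d},n)/\pi^j$ is irrational for all but finitely many $d$.*

*2) Let $\Sigma$ be a finite set of triples of integers $(k,n,l)$ with $n\ge k\ge2$ and $l\ge1$. Then the numbers*
$$\pi,\qquad L(g_{k,l^2d},n)\quad\big((k,n,l)\in\Sigma\big)$$
*are asymptotically independent.*

These results are unconditional. They do not give transcendence, since $d_0$ depends on $t$. We use Siegel's bound for class numbers and do not compute $d_0$.

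The last section contains applications to newforms, to Ramanujan's Lambert series and to Mahler measures.

## 2. Some facts about $G$-functions and singular moduli

We collect the results needed below. Details on $G$-functions can be found in [An1], [DGS] and [Le].

A series $F\in\mathbb Q[[z]]$ is a *$G$-function* if it has positive radius of convergence, satisfies a non-trivial linear differential equation over $\mathbb Q(z)$, and the least common denominator $d_T$ of its coefficients of index at most $T$ is $e^{O(T)}$. An equation over $\mathbb C(z)$ suffices. The $G$-functions form a ring stable under differentiation. By Eisenstein's theorem it contains the algebraic series in $\mathbb Q[[z]]$.

We shall twice use a classical remark on denominators. Suppose that $d_j\mid d_{j+1}$ and $d_j\le c^{\,j+1}$ for all $j$. If $j_1\ge\dots\ge j_r\geq 0$ have sum at most $T$, then $j_i\le T/i$. Therefore
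$$d_{j_1}\cdots d_{j_r}\ \text{ divides }\ \prod_{i=1}^r d_{\lfloor T/i\rfloor}\le c^{\,r+T(1+\log r)}.\tag{1}$$

Consider a system $Y'=AY$ with $A\in M_\mu(\mathbb Q(z))$. Define $A_j$ by $Y^{(j)}=A_jY$ for all solutions $Y$. Choose a non-zero $\Delta\in\mathbb Z[z]$ with $\Delta A\in M_\mu(\mathbb Z[z])$. The polynomial matrices $P_j=\Delta^jA_j/j!$ satisfy
$$(j+1)P_{j+1}=\Delta P_j'-j\Delta'P_j+P_j\,\Delta A .$$
Their entries thus have degree $O(j)$ and coefficients of size $e^{O(j)}$. The system satisfies *Galochkin's condition* if the least common denominator of the coefficients of $P_0,\dots,P_j$ is $e^{O(j)}$. We use two theorems about this condition.

* (Chudnovsky [CC]; see [DGS, Ch. VIII], [Le].) The condition holds if some solution has components which are $G$-functions linearly independent over $\mathbb Q(z)$.
* (Katz; see [DGS, Chs. III and VII], [Le].) A system satisfying the condition is *regular*: its solutions have at most polynomial growth in sectors at every point of $\mathbb P^1$.

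Regularity is preserved by tensor products and subquotients. Galochkin's condition passes to the dual system $Z'=-{}^tAZ$. Indeed, inverting the resolvent shows that the matrices $A_j^*$ of the dual system are given by
$$\frac{A_j^*}{j!}=\sum_{i=0}^j\frac{(-1)^i}{(j-i)!}\Big(\frac d{dz}\Big)^{j-i}\frac{{}^tA_i}{i!},$$
and divided derivatives introduce no new numerical denominators.

We turn to singular moduli. Fix $M$ and put $\tau_d=i\sqrt d/M$ and $\alpha_d=1/j(\tau_d)$, for $d$ large. The point $\tau_d$ has discriminant $-d'$ with $d'\asymp d$. The number $j(\tau_d)$ is an algebraic integer. Its conjugates are the values of $j$ at the points attached to the primitive reduced forms $(a,b,c)$ of discriminant $-d'$ [Co].

Let $D_d$ be the degree of $\alpha_d$. For every $\varepsilon>0$,
$$D_d\gg d^{1/3},\qquad \log(1/|\alpha_d|)\asymp d^{1/2},\qquad D_d+m(\alpha_d)\ll_\varepsilon d^{1/2+\varepsilon}.\tag{2}$$
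The first estimate follows from Siegel's theorem and the class number formula for orders. The second follows from the $q$-expansion of $j$. For the third, a reduced form contributes $O(\sqrt d/a)$ to $D_d+m(\alpha_d)$. Since $|b|\le a\le\sqrt{d'}$ and $a$ divides $b^2+d'$, the divisor bound gives
$$\sum_{(a,b,c)}\frac1a\ll d^{\varepsilon/2}\sum_{|b|\le\sqrt{d'}}\frac1{\max(1,|b|)}\ll d^\varepsilon .$$

Finally, let $E_2,E_4,E_6$ be the Eisenstein series with constant term $1$, and put $u=E_6/E_4$. By [Ma, Appendix I], there is $s_d\in\mathbb Q(\tau_d,\alpha_d)$ such that
$$E_2(\tau_d)-s_d\,u(\tau_d)=\frac{3M}{\pi\sqrt d}.\tag{3}$$

## 3. Proof of the theorems

### 3.1. Proof of Theorem 1.1

The auxiliary function is a variant of the graded Padé approximants of [CC]. The multiplicity estimate comes from Fuchs's relation, as in [BB]. We apply it at all the conjugates of $\alpha$ at once, which gains a factor $D$.

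**1) Data independent of $\alpha$.** By adjoining derivatives, extend $F_1,\dots,F_s$ to a vector $F=(F_1,\dots,F_\mu)$ of $G$-functions, linearly independent over $\mathbb Q(z)$, which satisfies a system $F'=AF$.

Let $\mathcal F=\mathbb Q(z,F_1,\dots,F_\mu)$, and let $\mathcal A$ be the algebraic closure of $\mathbb Q(z)$ in $\mathcal F$. Since $\mathcal F$ is finitely generated, $\mathcal A$ has finite degree $\gamma$ over $\mathbb Q(z)$. Write $\mathcal A=\mathbb Q(z,y)$ with $y\in\mathbb Q[[z]]$.

After reordering $F_{s+1},\dots,F_\mu$, there is $s'\ge s$ such that $F_1,\dots,F_{s'}$ is a basis of $\sum_i\mathcal AF_i$ over $\mathcal A$. Write
$$F_i=\sum_{j\le s'}a_{ij}F_j,\qquad a_{ij}\in\mathcal A .$$

If $Z$ solves $Z'=-{}^tAZ$, the vector
$$U=(Z_1,\dots,Z_\mu,1,y,\dots,y^{\gamma-1})$$
solves a fixed system $U'=BU$ over $\mathbb Q(z)$. By Section 2, this system satisfies Galochkin's condition and is regular. From now on, $\Delta$ and $P_j$ refer to $B$.

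Choose $\rho_0\le1$ so that $y$ and the $F_i$ are holomorphic on $|z|\le\rho_0$, and so that $\Delta$ has no zero and the $a_{ij}$ have no pole in $0<|z|\le\rho_0$. Put $\rho=\rho_0^2/4$.

**2) The relation.** Suppose that $\sum_{i\le s}c_iF_i(\alpha)=0$, where the $c_i$ are not all zero and lie in an extension $K$ of $\mathbb Q(\alpha)$ of degree $e$. We adjoin $y(\alpha)$ to $K$, so that $[K:\mathbb Q]\le\gamma eD$. Put
$$\lambda=\log(1/|\alpha|),\qquad \Theta=\frac{e\,(D+m(\alpha))}{\lambda}.$$
Then $\log4\le\lambda\le m(\alpha)$, and so $\Theta\ge1$. Throughout this proof, the constants in $O(\cdot)$ depend only on the data of step 1.

Let $Z$ be the solution of the dual system with $Z(\alpha)=(c_1,\dots,c_s,0,\dots,0)$. It is holomorphic on the disc $\mathbb D=\{|z-\alpha|<|\alpha|\}$. The function $\sum Z_iF_i$ has derivative zero and vanishes at $\alpha$. Hence
$$\sum_{i\le\mu}Z_iF_i=0\quad\text{on }\mathbb D.\tag{4}$$

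Let $R_\delta$ be the $\mathcal A$-span of the monomials of degree $\delta$ in the $Z_i$, inside the field of meromorphic functions on $\mathbb D$. Its dimension $H(\delta)$ satisfies $1\le H(\delta)\le(\delta+1)^\mu$. The graded ring $R=\bigoplus_\delta R_\delta$ is a domain. Since $\mathcal A$ is algebraically closed in $\mathcal F$ and the characteristic is zero, $R\otimes_{\mathcal A}\mathcal F$ is also a domain.

Consider the element
$$\ell=\sum_{i\le\mu}Z_i\otimes F_i=\sum_{j\le s'}\Big(\sum_ia_{ij}Z_i\Big)\otimes F_j .$$
It is non-zero, because $\sum_ia_{ij}Z_i$ takes the value $c_j$ at $\alpha$ for $j\le s$. Multiplication by $\ell$ is therefore injective from $R_{\delta-1}\otimes\mathcal F$ to $R_\delta\otimes\mathcal F$. By (4), each element of its image gives the zero function on $\mathbb D$. In particular this image is a proper subspace, so $H(\delta-1)<H(\delta)$.

Let $C_1\geq 1$ be a constant to be fixed in step 5, and let $C_0$ be large in terms of $C_1$. Put
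$$\varepsilon=\frac1{C_1\Theta},\qquad\delta_0=\lceil C_0\Theta^3\rceil,\qquad\sigma=\log(2\delta_0+1).$$
Since $H(2\delta_0)/H(\delta_0)\le \exp(\mu\sigma)$, there is $\delta$ with $\delta_0<\delta\le2\delta_0$ such that $H=H(\delta)$ and $\nu=H(\delta)-H(\delta-1)$ satisfy
$$\frac\nu H\le\log\frac{H(\delta)}{H(\delta-1)}\le\frac{\mu\sigma}{\delta_0}.\tag{5}$$

Choose bases of $R_{\delta-1}$ and $R_\delta$ consisting of monomials, and denote the second by $X_1,\dots,X_H$. The entries of the matrix of multiplication by $\ell$ lie in $\sum_i\mathcal AF_i$. After multiplication by a non-zero element of $\mathbb Z[z]$, they are integer polynomials in $z,y,F$, of degree at most $\gamma$ in $(y,F)$.

This matrix has rank $H-\nu$, and it gives $H-\nu$ independent relations among the functions $X_b$. By Cramer's rule, there are $\Phi_1,\dots,\Phi_\nu$ among the $X_b$ such that
$$WX_b=\sum_{j\le\nu}W_{bj}\Phi_j\qquad(1\le b\le H).\tag{6}$$
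Here $W\neq0$, and $W$ and the $W_{bj}$ are integer polynomials in $z,y,F$, of degree at most $\gamma(H-1)$ in $(y,F)$.

**3) The auxiliary function.** Let $T$ be an integer tending to infinity, with all the preceding data fixed. Terms $o(T)$ may depend on all these data. Put $J=\lceil\varepsilon T\rceil$. We look for
$$f=\sum_{a<\gamma}\sum_{b\le H}p_{ab}(z)\,y^aX_b,\qquad p_{ab}\in\mathbb Z[z],\quad\deg p_{ab}<J .$$
By (6),
$$Wf=\sum_{j\le\nu}\Lambda_j\Phi_j,\qquad\Lambda_j=\sum_{a,b}p_{ab}\,y^aW_{bj}\in\mathbb Q[[z]].\tag{7}$$

We require each $\Lambda_j$ to vanish at $0$ to order at least $T$. This gives $\nu T$ linear equations in at least $\varepsilon HT$ unknowns. By (5), the ratio of equations to unknowns is at most $\mu\sigma/(\varepsilon\delta_0)$.

Apply (1) with $r=\gamma H$, noting that $\log(\gamma H)=O(\sigma)$. Together with Cauchy's inequalities on $|z|=\rho_0$, it shows that the equations can be written with integer coefficients of size at most $\exp(O(\sigma T)+o(T))$.

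As $C_0\to\infty$, the quantity $\sigma^2/(\varepsilon^2\delta_0)$ tends to $0$, uniformly for $\Theta\ge1$. For $C_0$ large, Siegel's lemma therefore gives a non-zero solution with
$$\log\max|\text{coefficients of the }p_{ab}|\le O\Big(\frac{\sigma^2}{\varepsilon\delta_0}\Big)T+o(T)\le\varepsilon T\tag{8}$$
for all large $T$. The $y^aX_b$ form a basis of $R_\delta$ over $\mathbb Q(z)$, so $f\ne0$. Let $T'$ be the order of $f$ at $\alpha$.

**4) The multiplicity estimate.** We claim that
$$DT'\le\gamma HJ+o(T).\tag{9}$$
In this step, $c,c',c''$ denote numbers independent of $T$.

The vector $v=(y^aX_b)$ satisfies a system $v'=Ev$ over $\mathbb Q(z)$ which does not depend on $T$. This system is regular, because the differential module $R_\delta$ is a subquotient of a tensor power of the module defined by $B$.

Write $f=p\cdot v$. Let $\mathcal L$ be the monic operator over $\mathbb Q(z)$ of least order $r\le\gamma H$ which annihilates $f$. Define rows by $p_0=p$ and $p_{i+1}=p_i'+p_iE$, so that $f^{(i)}=p_i\cdot v$. The components of $v$ are linearly independent over $\mathbb Q(z)$. Hence $p_0,\dots,p_{r-1}$ are independent, and $\mathcal L$ expresses $p_r$ in terms of them. It follows that the solutions of $\mathcal L$ are exactly the functions $p\cdot\tilde v$ with $\tilde v'=E\tilde v$.

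These solutions are holomorphic away from the poles of $E$. They and their first $r$ derivatives are bounded by a multiple of $|z-x|^{-c}$ in sectors at a pole $x$, and by a multiple of $|z|^{J+c}$ in sectors at infinity.

The Wronskian of $\mathcal L$ has a rational logarithmic derivative and moderate growth. It is thus a constant multiple of a finite product $\prod_x(z-x)^{e_x}$. The preceding bounds give $\Re e_x\ge-c'$ at the poles of $E$, $\Re e_x\ge0$ elsewhere, and
$$\sum_x\Re e_x\le rJ+c'.$$

The Taylor coefficients of $f$ at $\alpha$ lie in $K$. Applying an embedding $\iota:K\to\mathbb C$ gives a series $f^\iota$ in powers of $z-\iota\alpha$, of order $T'$, which is annihilated by $\mathcal L$. This series converges. Indeed, it is a polynomial in $z$ and in the solution of $U'=BU$ taking the value $\iota(U(\alpha))$ at the ordinary point $\iota\alpha$.

Taking $f^\iota$ as a member of a basis of solutions, we get $\Re e_{\iota\alpha}\ge T'-c''$. The points $\iota\alpha$ take $D$ distinct values, and (9) follows.

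**5) Conclusion.** Put $\xi=f^{(T')}(\alpha)/T'!$, a non-zero element of $K$. By (9), the ratio $T'/T$ is bounded as $T\to\infty$.

Each $y^aX_b$ is a product of $\delta+1$ components of $U$, and $\Delta^jU^{(j)}/j!=P_jU$. Use Leibniz's rule, and apply (1) with $r=\delta+1$ to the denominators of the $P_j$. We obtain
$$Q\,\Delta(\alpha)^{T'}\xi=\sum_{\mathbf m}\Pi_{\mathbf m}(\alpha)\,U(\alpha)^{\mathbf m},$$
where $\mathbf m$ runs over the multi-indices of length $\delta+1$, $Q$ is a positive integer, and $\Pi_{\mathbf m}\in\mathbb Z[z]$ has degree at most $J+O(T')$. By (8), the integer $Q$ and the coefficients of the $\Pi_{\mathbf m}$ have size at most
$$\exp\big(O(\varepsilon T+\sigma T')+o(T)\big).$$
The numbers $U(\alpha)^{\mathbf m}$ do not depend on $T$. Hence
$$h(\xi)\le O\big((1+h(\alpha))(\varepsilon T+\sigma T')\big)+o(T).$$
Liouville's inequality $\log|\xi|\ge-[K:\mathbb Q]\,h(\xi)$ now gives
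$$\log|\xi|\ge-O\big(\lambda\Theta(\varepsilon T+\sigma T')\big)-o(T).\tag{10}$$

For the upper bound, Schwarz's lemma on $|z|\le\rho_0$ and (8) show that, for $|z|\le2|\alpha|$,
$$|\Lambda_j(z)|\le(2|\alpha|/\rho_0)^T\exp(\varepsilon T+o(T))\le\exp(-\lambda T/2+\varepsilon T+o(T)).$$
Fix a circle centred at $\alpha$, of radius between $|\alpha|/3$ and $|\alpha|/2$, on which $W$ does not vanish. Its radius is at least $\exp(-2\lambda)$. By (7) and Cauchy's inequality on this circle,
$$\log|\xi|\le-\lambda T/2+\varepsilon T+2\lambda T'+o(T).\tag{11}$$

Comparing (10) and (11), we find
$$T\le C_2\Theta(\varepsilon T+\sigma T')+o(T),$$
where $C_2\geq 1$ depends only on the data of step 1. Take $C_1=2C_2$, so that $C_2\Theta\varepsilon=1/2$. By (9),
$$\frac T2\le C_2\Theta\sigma\,\frac{\gamma H\varepsilon T}{D}+o(T)=\frac{\gamma\sigma H}{D}\cdot\frac T2+o(T).$$
Letting $T\to\infty$ gives
$$D\le\gamma\sigma H\le\gamma(2\delta_0+1)^{\mu+1}=O(\Theta^{3\mu+3}).$$
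This proves the theorem, with $\kappa=3\mu+3$. ∎

### 3.2. Proof of Theorem 1.2

The Chudnovskys evaluated $G$-functions at particular singular moduli in order to approximate multiples of $\pi$ [CC2]. Points of growing degree near the cusp appear in the transcendence proofs of [BDGP] and [An2]. Here we apply Theorem 1.1 at the points $\alpha_d$.

Put $z=1/j(\tau)$, so that $q\in z+z^2\mathbb Z[[z]]$, and write $S_{a,\nu}=S_\nu(G_a;\tau)$.

**Lemma 3.1.** *As series in $z$, the functions*
$$u,\qquad E_2,\qquad u^{w_a}S_{a,\nu}\quad(1\le a\le m,\ 1\le\nu\le w_a-1)\tag{12}$$
*are $G$-functions, algebraically independent over $\mathbb C(z)$.*

*Proof.* These series converge near $0$. The Fourier coefficients of the $G_a$ have bounded denominators. Hence the coefficients of index at most $T$ in (12), first in $q$ and then in $z$, have a common denominator dividing a fixed integer times a fixed power of $\operatorname{lcm}(1,\dots,T)$.

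Let $\omega=E_4^{1/4}={}_2F_1(\frac1{12},\frac5{12};1;1728z)$. Classically, $\omega$ and $\tau\omega$ solve the same hypergeometric equation. Ramanujan's differential equations give
$$u=\omega^2\sqrt{1-1728z},\qquad\frac{dz}{d\tau}=2\pi i\,zu,\qquad E_2=u+12z\sqrt{1-1728z}\;\omega\frac{d\omega}{dz}.\tag{13}$$

Fix $\tau_0$ in the upper half-plane and put
$$I_{a,r}=\int_{\tau_0}^\tau G_a(t)\,t^r\,dt\qquad(0\le r\le w_a-2).$$
The quotient $G_a/\omega^{w_a}$ is algebraic in $z$. By (13), $dI_{a,r}/dz$ is an algebraic function times $(\tau\omega)^r\omega^{w_a-2-r}$. Thus $I_{a,r}$ satisfies a regular linear differential equation over $\mathbb C(z)$. Moreover,
$$S_{a,\nu}=\frac{(2\pi i)^\nu}{(\nu-1)!}\int_{\tau_0}^\tau G_a(t)(\tau-t)^{\nu-1}dt+(\text{a polynomial in $\tau$ of degree}\le\nu),\tag{14}$$
as one sees by differentiating $\nu$ times. So each function in (12) is a polynomial in $z$, $\sqrt{1-1728z}$, $\omega$, $d\omega/dz$, $\tau\omega$ and the $I_{a,r}$. It therefore satisfies a linear differential equation, and is a $G$-function.

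For the independence, we may assume that $4\mid N$. Put $\Gamma=\Gamma_1(N)$, and let $\mathcal C$ be its field of modular functions. The form $v=(\sum_xq^{x^2})^2$ has weight $1$ on $\Gamma$, and $v/\omega$ is algebraic in $z$. The relations (14) are triangular in the $I_{a,r}$. In view of (13), it suffices to show that the field
$$\mathcal P=\mathcal C\big(v,\,dv/dz,\,\tau,\,(I_{a,r})\big)$$
has transcendence degree $3+\sum_a(w_a-1)$ over $\mathcal C$.

The span of $v$, $\tau v$, $1$ and the $I_{a,r}$ is stable under $\Gamma$. It is the solution space of a regular differential equation over $\mathcal C$, whose Picard–Vessiot field is $\mathcal P$. By Schlesinger's density theorem, the transcendence degree of $\mathcal P$ is the dimension of the Zariski closure $\mathcal G$ of the monodromy group [PS, Chs. 1 and 5].

Let $V_a$ be the representation of $SL_2(\mathbb C)$ on binary forms of degree $w_a-2$. The function
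$$\mathbf I_a(\tau)=\int_{\tau_0}^\tau G_a(t)(X-tY)^{w_a-2}dt\in V_a$$
satisfies $\mathbf I_a(\gamma\tau)=\gamma\mathbf I_a(\tau)+\mathbf c_a(\gamma)$ for $\gamma\in\Gamma$, where $\mathbf c_a$ is a cocycle. This realizes $\mathcal G$ as a subgroup of $(\bigoplus V_a)\rtimes SL_2(\mathbb C)$. It maps onto $SL_2(\mathbb C)$, and the kernel is a subrepresentation of $\bigoplus V_a$.

Suppose that this kernel is proper. By Schur's lemma, there is a non-trivial combination $G=\sum\beta_aG_a$ of forms of one weight $w$ whose cocycle $\sum\beta_a\mathbf c_a$ extends to an algebraic cocycle of $SL_2(\mathbb C)$. By complete reducibility, this cocycle is a coboundary. After adding a constant vector, $\sum\beta_a\mathbf I_a$ is therefore $\Gamma$-equivariant.

Substituting $(X,Y)=(\tau,1)$ gives a holomorphic function of weight $2-w<0$ on $\Gamma$, with polynomial growth at the cusps. Such a function vanishes. Its derivative of order $w-1$ is $(w-2)!\,G$, so $G=0$, a contradiction. Hence $\dim\mathcal G=3+\sum(w_a-1)$. ∎

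We now prove the theorem. Fix $t$ and put $w=\max w_a$. By Lemma 3.1, the monomials of degree at most $t(w+1)$ in the functions (12) satisfy the hypothesis of Theorem 1.1. Let $\kappa$ be the resulting exponent, and put $\varepsilon=1/(10\kappa)$.

Suppose that $P\big(\pi,(S_{a,\nu}(\tau_d))\big)=0$, where $P\ne0$ has degree at most $t$ and coefficients in a field $K_0$ of degree at most $d^\varepsilon$. Consider
$$(Y_2-s_dY_1)^t\,Y_1^{tw}\,P\Big(\frac{3M}{\sqrt d\,(Y_2-s_dY_1)},\Big(\frac{Y_{a,\nu}}{Y_1^{w_a}}\Big)\Big).$$
This is a polynomial of degree at most $t(w+1)$. It is non-zero, because the rational functions substituted into $P$ are algebraically independent. By (3), it vanishes at the values of the functions (12) at $z=\alpha_d$.

Its coefficients lie in $K_0(i,\sqrt d,\alpha_d)$, which has degree at most $4d^\varepsilon$ over $\mathbb Q(\alpha_d)$. For large $d$, Theorem 1.1 and (2) then give
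$$d^{1/3}\ll D_d\ll d^{2\varepsilon\kappa}=d^{1/5}.$$
Thus $d$ is bounded, independently of $P$ and $K_0$. ∎

### 3.3. Proof of Theorem 1.3

Let $\chi$ be the non-trivial character modulo $4$. For $w\ge3$, there is an Eisenstein series of weight $w$ on $\Gamma_1(4)$, with rational constant term, of the form
$$\mathcal E_w=\text{constant}+\sum_{m,y\ge1}\chi(m)^w\,m^{w-1}q^{my}.$$
The next lemma is the Fourier expansion of an Eisenstein–Kronecker series. Expansions of this type are used for Mahler measures in [RV] and [Ber].

**Lemma 3.2.** *Let $n\ge k\ge2$ and $w=2n-k+1$. There is a rational number $r_{k,n}$ such that*
$$L(g_{k,d},n)=r_{k,n}\pi^w+\frac2{(2\sqrt d)^w}\sum_{\nu=1}^n b_\nu\frac{(\pi\sqrt d)^\nu}{(\nu-1)!}\,S_{w-\nu}\big(\mathcal E_w;\,i\sqrt d/4\big),\tag{15}$$
*where*
$$b_\nu=\binom{w-\nu-1}{n-k}+(-1)^{k-1}\binom{w-\nu-1}{n-1}.$$
*In particular, $b_n=1$.*

*Proof.* Since $w\ge3$, we have the absolutely convergent sum
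$$L(g_{k,d},n)=\frac12\sum_{(x,y)\ne(0,0)}\frac{\varphi_k(x)}{(x+iy\sqrt d)^{n-k+1}(x-iy\sqrt d)^n}.$$
The function $\varphi_k$ has period $4$ and satisfies
$$\varphi_k(-x)=(-1)^w\varphi_k(x),\qquad\sum_{x\bmod4}\varphi_k(x)\,i^{mx}=2i^{k-1}\chi(m)^w.$$
The terms with $y=0$ give $\sum_{x\ge1}\varphi_k(x)x^{-w}$, which lies in $\mathbb Q\pi^w$ by Euler's formulas. The contributions of $y$ and $-y$ are equal.

For $Y>0$, decomposition into partial fractions gives
$$\frac1{(x+iY)^{n-k+1}(x-iY)^n}=(-1)^n\sum_{\nu=1}^n(2iY)^{\nu-w}\left[\frac{\binom{w-\nu-1}{n-1}}{(x+iY)^\nu}+\frac{\binom{w-\nu-1}{n-k}}{(-x+iY)^\nu}\right].$$
Lipschitz's formula, applied to each class modulo $4$, gives
$$\sum_{x\in\mathbb Z}\frac{\varphi_k(x)}{(x+iY)^\nu}=2i^{k-1}\frac{(-\pi i/2)^\nu}{(\nu-1)!}\sum_{m\ge1}\chi(m)^wm^{\nu-1}e^{-\pi mY/2}.$$
For $\nu=1$ the sum is taken symmetrically, and no constant term appears because $\varphi_k$ has mean zero.

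Since $(-1)^{n+k-1}i^{k-1-w}=1$, these two formulas yield
$$\sum_{x\in\mathbb Z}\frac{\varphi_k(x)}{(x+iY)^{n-k+1}(x-iY)^n}=\frac2{(2Y)^w}\sum_{\nu=1}^nb_\nu\frac{(\pi Y)^\nu}{(\nu-1)!}\sum_{m\ge1}\chi(m)^wm^{\nu-1}e^{-\pi mY/2}.$$
Take $Y=y\sqrt d$ and sum over $y\ge1$. As $y^{\nu-w}m^{\nu-1}=m^{w-1}/(my)^{w-\nu}$, we obtain (15). ∎

Consider the forms $\mathcal E_w(l\tau)$, for the distinct pairs $(w,l)$ arising from $\Sigma$. They are linearly independent. Indeed, forms of different weights are independent, and in a given weight the first non-constant term of $\mathcal E_w(l\tau)$ is $q^l$. We apply Theorem 1.2 to them with $M=4$, noting that
$$S_\nu(\mathcal E_w;l\tau)=l^\nu S_\nu\big(\mathcal E_w(l\,\cdot);\tau\big).$$

Formula (15), with $l^2d$ in place of $d$, expresses each $L(g_{k,l^2d},n)$ as a polynomial in the numbers of Theorem 1.2. These polynomials have bounded degree and coefficients in $\mathbb Q(\sqrt d)$.

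Regard $\pi$ and the $S_\nu$ as indeterminates. The polynomials are then affine in the $S_\nu$, and different pairs $(w,l)$ involve disjoint sets of these variables. For fixed $(w,l)$, the integer $n$ determines $k$. Since $b_n=1$, the smallest index of $S$ occurring in (15) is $w-n$. The linear parts are therefore triangular, so these polynomials and $\pi$ are algebraically independent.

Consequently, a non-zero relation of bounded degree between $\pi$ and the $L$-values, over a field $K_0$, gives a non-zero relation of bounded degree between the numbers of Theorem 1.2, over $K_0(\sqrt d)$. This proves 2). Assertion 1) follows by taking $\Sigma=\{(k,n,1)\}$ and $t=|j|+1$. ∎

## 4. Some applications

### 4.1. Newforms of fixed weight

The series $g_{k,d}$ are in general not eigenforms. We can nevertheless deduce a result on newforms, with the weight and the point $n$ both fixed. We write $\mathbb Q(f)$ for the field generated by the coefficients of $f$.

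**Theorem 4.1.** *Let $n\ge k\ge2$ and $\theta_1,\dots,\theta_s\in\mathbb C$. There are infinitely many newforms $f$ of weight $k$ and character $\chi^k$, with real coefficients and complex multiplication by $\mathbb Q(i)$, such that*
$$L(f,n)\notin\mathbb Q(f)\theta_1+\dots+\mathbb Q(f)\theta_s .$$

For example, take $k=n=2$, $\theta_1=1$ and $\theta_2=\pi^2$. By the functional equation, infinitely many newforms of weight $2$ and trivial character have both real numbers $L(f,2)$ and $L'(f,0)$ outside $\mathbb Q(f)$. The theorem does not assert that $\mathbb Q(f)=\mathbb Q$ for any of them.

*Proof.* Let $\mathcal N$ be the set of newforms of the stated type, and suppose that the conclusion fails. After adding finitely many numbers to the $\theta_j$, we may assume that $L(f,n)\in\sum_j\mathbb Q(f)\theta_j$ for all $f\in\mathcal N$. Apply Theorem 1.3 with $t=1$ and $\Sigma=\{(k,n,l):1\le l\le s+1\}$. Let $\varepsilon$ be the resulting exponent, and fix an integer $r>2/\varepsilon$.

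We choose $d$ by a counting argument going back to Prachar [Pr]. Let $X$ be large. By the Siegel–Walfisz theorem, uniformly for $1\le a\le(\log X)^2$, there are $\gg X/\log X$ integers $b\in(X,2X]$ for which $4ab+1$ is prime. Some $b$ therefore works for at least $r$ values of $a$.

Let $p_1,\dots,p_r$ be the resulting primes. Put $c=p_1\cdots p_r$ and $d=c^2$. Then
$$\operatorname{lcm}(p_1-1,\dots,p_r-1)\le8X(\log X)^{2r}\le c^{2/r}.$$
The $p_j$ split in $\mathbb Z[i]$. Hence, for $X$ large, the groups $(\mathbb Z[i]/4lc)^\times$ with $l\le s+1$ are all killed by one integer $E$, with $4\mid E$ and $E\ll c^{2/r}$. The field $K_0=\mathbb Q(e^{2\pi i/E})$ then has degree at most $d^\varepsilon$.

Fix $l\le s+1$ and put $\mathfrak m=4lc$. Define $\phi(x+iy)=\varphi_k(x)/2$ if $lc\mid y$, and $\phi(x+iy)=0$ otherwise. This is a function on $\mathbb Z[i]/\mathfrak m$, and
$$L(g_{k,l^2d},n)=\sum_{\beta\in\mathbb Z[i]\setminus\{0\}}\phi(\beta)\,\beta^{k-1}|\beta|^{-2n}.$$
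For rational integers $a$ prime to $\mathfrak m$, we have $\phi(a\beta)=\chi(a)^{k-1}\phi(\beta)$.

Group the terms according to the ideal $(\beta,\mathfrak m)=(\beta_0)$, and write $\beta=\beta_0\beta'$. Expand $\beta'\mapsto\phi(\beta_0\beta')$ in characters $\psi$ of $(\mathbb Z[i]/(\mathfrak m/\beta_0))^\times$. This expresses $L(g_{k,l^2d},n)$ as a $K_0$-linear combination of sums
$$\sum_{\beta'}\psi(\beta')\,\beta'^{\,k-1}|\beta'|^{-2n},$$
in which $\psi(a)=\chi(a)^{k-1}$ for all integers $a$ prime to $\mathfrak m$.

Such a sum vanishes unless $\psi(i)i^{k-1}=1$. In that case $(\beta)\mapsto\psi(\beta)\beta^{k-1}$ is a Hecke character. The associated primitive character defines a newform $f$ of weight $k$ and character $\chi^k$, with $\mathbb Q(f)\subset K_0$ [Mi, Theorem 4.8.2]. The sum equals $4L(f,n)$ times finitely many Euler factors, which lie in $K_0$.

For $\beta$ prime to $\mathfrak m$, we have $\psi(\beta)\psi(\bar\beta)=\chi(\beta\bar\beta)^{k-1}=1$. The coefficients of $f$ are therefore real, and $f\in\mathcal N$.

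It follows that the $s+1$ numbers $L(g_{k,l^2d},n)$ lie in $\sum_{j\le s}K_0\theta_j$. They are thus linearly dependent over $K_0$. For $X$ large, this contradicts Theorem 1.3. ∎

### 4.2. Lambert series and Mahler measures

Let $r\ge3$ be odd. Ramanujan's formula for $\zeta(r)$ involves the series
$$\mathcal S_r(\tau)=\sum_{m\ge1}\frac{q^m}{m^r(1-q^m)}.$$
Gun, Murty and Rath [GMR] showed that, for all but finitely many algebraic $\tau$, at least one of $\mathcal S_r(\tau)$ and $\mathcal S_r(-1/\tau)$ is transcendental. Their argument does not say which one.

The series $\mathcal S_r$ is a rational multiple of $S_r(E_{r+1};\tau)$. Theorem 1.2 therefore shows that *the number*
$$\sum_{m\ge1}\frac1{m^r\,(e^{2\pi m\sqrt d}-1)}$$
*is irrational for all but finitely many $d$.*

Finally, consider the Laurent polynomial
$$P_\tau=X+\frac1X+Y+\frac1Y+Z+\frac1Z-t-\frac1t,\qquad t=\Big(\frac{\eta(\tau)\eta(6\tau)}{\eta(2\tau)\eta(3\tau)}\Big)^6.$$
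For $\tau=i\sqrt d$, it defines a $K3$ surface of Picard number $20$. By Bertin's formula [Ber, Théorème 1.1], its logarithmic Mahler measure is
$$m(P_{i\sqrt d})=\pi\sqrt d+S_1(G;i\sqrt d),$$
where
$$G=\frac{E_4(\tau)-4E_4(2\tau)+9E_4(3\tau)-36E_4(6\tau)}{60}.$$
By Theorem 1.2, *the numbers $\pi$ and $m(P_{i\sqrt d})$ are asymptotically independent. In particular, $m(P_{i\sqrt d})$ is irrational for all but finitely many $d$.*
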